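\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\CP}{\mathbb C\mathbf P}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Complex patchworking without convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Viro's theorem says that a complex hypersurface glued along a convex subdivision of a lattice polytope is isotopic to an algebraic one. We show that the convexity hypothesis can be dropped in $\CP^n$ for all $n\ge4$ and all degrees $d\ge3$, with at most finitely many exceptional pairs $(n,d)$. The same holds for all large dilates of any non-singular polytope of dimension at least $4$. In every dimension and degree, the glued hypersurface is isotopic to a symplectic one and satisfies the Lefschetz hyperplane theorem.
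\end{abstract}

\maketitle
\tableofcontents

\subsection*{Notation}
We fix a non-singular lattice polytope $\Delta\subset\R^n$ with $n\ge2$. It defines a complex toric variety $Y$, with real part $\R Y$, and an ample line bundle $L$. We write $V$ for a non-singular algebraic hypersurface cut out by a section of $L$, and $d$ for the largest integer dividing $c_1(L)$. The standard simplex is $\Delta_n$, so $\Delta=d\Delta_n$ corresponds to hypersurfaces of degree $d$ in $\CP^n$.

Let $\T=(\R/2\pi\Z)^n$, and let $\omega$ be a $\T$-invariant K\"ahler form on $Y$ with moment polytope $\Delta$. The moment map and the argument present $Y$ as a quotient of $\Delta\times\T$. Over the relative interior of a face $F$, one divides $\T$ by the subtorus $F^\perp$ annihilating the directions of $F$. In these coordinates $(x,\theta)$ one has $\omega=\sum dx_j\wedge d\theta_j$, and complex conjugation is $\theta\mapsto-\theta$.

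All isotopies are ambient. They are smooth when both submanifolds are smooth, and topological otherwise. The total Betti number over $\Z/2\Z$ is denoted by $b_*$.

\section{Introduction}

\subsection{Isotopy type of complex patchworks}
We begin with the complex version of Viro's construction. Let $\Gamma$ be a subdivision of $\Delta$ into lattice polytopes. Let
\[
f=\sum_{a\in A}c_az^a,\qquad c_a\in\C^*,
\]
where $A\subset\Delta\cap\Z^n$ contains the vertices of $\Gamma$. For a cell $\sigma$ of $\Gamma$, of any dimension, put
\[
f^\sigma=\sum_{a\in A\cap\sigma}c_az^a,\qquad
\mu_\sigma(z)=\frac{\sum_{a\in A\cap\sigma}|c_az^a|\,a}{\sum_{a\in A\cap\sigma}|c_az^a|}.
\]
We call $(\Gamma,f)$ a \emph{patchworking datum} if no $f^\sigma$ vanishes together with its differential at a point of $(\C^*)^n$. The associated \emph{complex patchwork} is
\[
M_{\Gamma,f}=\bigcup_{\sigma\in\Gamma}\big\{(\mu_\sigma(z),\arg z): z\in(\C^*)^n,\ f^\sigma(z)=0\big\}\subset Y.
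\]
Other weights in the definition of $\mu_\sigma$ give an isotopic subset. If $f$ is real, then $X_{\Gamma,f}=M_{\Gamma,f}\cap\R Y$ is the usual real patchwork. If moreover $\Gamma$ is a triangulation with vertex set $A$, then $X_{\Gamma,f}$ is the $T$-hypersurface given by the signs of the $c_a$.

When $\Gamma$ is convex, Viro's theorem \cite{Vir06} provides an isotopy from $M_{\Gamma,f}$ to $V$. Itenberg and Shustin \cite{IS03} studied the non-convex case in $\CP^n$, in order to understand how far such patchworks are from algebraic hypersurfaces. They showed that these can be smoothed into almost complex submanifolds, and derived restrictions on their real parts. To our knowledge, it has remained open for $n\ge3$ whether $M_{\Gamma,f}$ is always isotopic to $V$. One cannot simply reduce to the convex case by flips, since graphs of flips may be disconnected \cite{San05}.

\begin{thm}\label{thm:proj}
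Assume that $n\ge4$ and $d\ge12$, or that $n\ge11$ and $d\ge3$. Then for every patchworking datum $(\Gamma,f)$ on $d\Delta_n$, convex or not, $M_{\Gamma,f}$ is isotopic in $\CP^n$ to a non-singular algebraic hypersurface of degree $d$.
\end{thm}

This is a special case of our main result. For $n\ge4$ and $m\ge3$, set
\[
g(n,m)=\lfloor m/3\rfloor^4\cdot\max\left\{\lfloor m/2\rfloor^{\,n-4},\ \binom{n-4}{\lfloor (n-4)/2\rfloor}\right\}.
\]

\begin{thm}\label{thm:main}
Let $n\ge4$. Assume that $\Delta$ contains the image of $m\Delta_n$ under an affine automorphism of $\Z^n$, with $g(n,m)\ge8d+9$. Then $M_{\Gamma,f}$ is isotopic to $V$ for every patchworking datum $(\Gamma,f)$ on $\Delta$.
\end{thm}

The dilate $k\Delta$ contains a copy of $k\Delta_n$, and its class has divisibility $kd$. So the hypothesis holds for all large dilates of any $\Delta$. We do not settle the isotopy problem for $n=3$, for quadrics, or for the finitely many pairs $(n,d)$ with $n\ge4$, $d\ge3$ and $g(n,d)<8d+9$. Theorems \ref{thm:model} and \ref{thm:taut}(1) give partial results in those cases.

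\subsection{Heredity, Poincar\'e duality, and Euler characteristic}
Our starting point is the work of Brugall\'e, L\'opez de Medrano and Rau \cite{BLR22}, who extended the bounds of Renaudineau and Shaw \cite{RS23} to non-convex unimodular triangulations. They work on the polytope, with cosheaves built from the groups $\sigma^\perp/F^\perp$ attached to a simplex $\sigma$ in a face $F$. They recover the Hodge numbers of $V$ from three properties that do not need convexity: a Lefschetz theorem, which they call heredity, Poincar\'e duality, and an equality of Euler characteristics. We run the same three steps on the hypersurface itself, for an arbitrary subdivision.

A \emph{hypersurface} of a closed oriented $2n$-manifold will mean a smooth closed oriented submanifold of real codimension $2$. Its \emph{exterior} $E$ is the complement of an open tubular neighbourhood. The hypersurface is \emph{taut} if the pair $(E,\partial E)$ is $(n-1)$-connected. Its inclusion in the ambient manifold is then $(n-1)$-connected. The Morse-theoretic proof of the Lefschetz theorem shows that $V$ is taut.

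\begin{thm}\label{thm:model}
For every $n\ge2$ and every patchworking datum $(\Gamma,f)$ on $\Delta$, there is a symplectic hypersurface $M\subset(Y,\omega)$, dual to $c_1(L)$, with the following properties.
\begin{enumerate}
\item (Smoothing, Proposition \ref{prop:iso}) $M$ is isotopic to $M_{\Gamma,f}$. If $f$ is real, then $M$ is invariant under conjugation and $M\cap\R Y$ is isotopic to $X_{\Gamma,f}$ in $\R Y$.
\item (Heredity, Proposition \ref{prop:her}) $M$ is taut.
\item (Euler characteristic, Proposition \ref{prop:euler}) $M$ and $V$ have the same Euler characteristic, signature and integral homology.
\end{enumerate}
\end{thm}

For curves, the symplectic statement goes back to Itenberg and Shustin \cite{IS02}. In higher dimension, symplectic models of \emph{convex} patchworks were obtained by cutting off monomials, see \cite{Mik04,Abo06}. Heredity will come from a skeleton of $Y\setminus M$ assembled from the groups $\sigma^\perp/F^\perp$, now taken in $\T$. Skeleta of this shape are known for algebraic hypersurfaces \cite{RSTZ14}. The recent papers \cite{Che26,Den26} prove duality theorems for the spectral sequences and cosheaves attached to real patchworks, which is a different question.

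The passage from Theorem \ref{thm:model} to an isotopy is purely topological. A \emph{stabilization} adds an unknotted summand $S^{n-1}\times S^{n-1}$ to a hypersurface. A \emph{trivial system of genus $g$} records $g$ such summands by a condition on a Seifert form. Both notions are defined in Section \ref{sec:memb}.

\begin{thm}\label{thm:taut}
Let $Y$ be any closed oriented simply connected manifold of dimension $2n\ge8$. Let $c\in H^2(Y;\Z)$ satisfy $c(H_2(Y;\Z))=d\Z$ with $d\ge1$. Let $M_0$ and $M_1$ be taut hypersurfaces dual to $c$, with $\chi(M_0)=\chi(M_1)$.
\begin{enumerate}
\item They become isotopic after the same number of stabilizations.
\item If $M_0$ has a trivial system of genus $8d+9$, they are isotopic.
\end{enumerate}
\end{thm}

Taut submanifolds were studied by Kato and Matsumoto \cite{KM72} and by Freedman \cite{Fre76,Fre77}, to whom stable uniqueness results of this kind are due. We prove (1) in full because we need isotopies and our exteriors need not be simply connected. The proof of (2) adapts to codimension $2$ the cancellation scheme of \cite{GRW18}, in which two handles are compared by means of disjoint ones. The use of Seifert forms to find trivial handles in algebraic hypersurfaces follows \cite{Fre77,Rud84,BFLL18}.

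\subsection{Real patchworks}
We do not claim that the isotopy of Theorem \ref{thm:main} is symplectic or commutes with conjugation. Non-convex patchworking can indeed produce non-algebraic real pictures \cite{BB08}. The theorem does exhibit $X_{\Gamma,f}$ as the fixed set of a smooth involution of $V$. In addition, Theorem \ref{thm:model} gives the following with no assumption on $n$ or $d$.

\begin{cor}\label{cor:real}
For every real patchworking datum one has $b_*(X_{\Gamma,f})\le b_*(V)$. If $n$ is odd and equality holds, then $\chi(X_{\Gamma,f})$ is congruent modulo $16$ to the signature of $V$.
\end{cor}

In projective spaces this overlaps with the restrictions of \cite{IS03}. For unimodular triangulations it follows from the finer results of \cite{BLR22}.

\section{Preliminaries}

\subsection{Weighted least squares}
Let $p=(p_a)_{a\in A}$ be a probability vector, and let $T_p\subset\R^n$ be the direction of the affine span of its support. For $\xi\in T_p$, consider the equations
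\begin{equation}\label{eq:constr}
\sum v_a=0,\qquad\sum v_a\,a=\xi .
\end{equation}
Let $D_p\xi\in\R^A$ be the solution, supported in the support of $p$, that minimizes $\sum v_a^2/p_a$. By Lagrange multipliers, it is the only solution of the form $v_a=p_ah(a)$ with $h$ affine. The first part of the next lemma is classical \cite{Ste89}.

\begin{lemma}\label{lem:ls}
There is a constant $C$, depending only on $A$, such that $|D_p\xi|\le C|\xi|$. If $p'\to p$ and $\xi\in T_p$, then $D_{p'}\xi\to D_p\xi$.
\end{lemma}

\begin{proof}
Write $v=D_p\xi=(p_ah(a))$. Let $K$ be the closed cone of all $r\in\R^A$ such that each $r_a$ is zero or has the sign of $v_a$. If $r\in K$ satisfies $\sum r_a=0$ and $\sum r_aa=0$, then $\sum r_ah(a)=0$, which forces $r=0$. So the map $r\mapsto(\sum r_a,\sum r_aa)$ is bounded away from zero on the unit vectors of $K$. There are finitely many possible cones $K$, and the bound follows.

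For $p'$ near $p$, the vector $v$ competes in the minimization defining $v'=D_{p'}\xi$. Hence
\[
\limsup\sum (v'_a)^2/p'_a\le\sum v_a^2/p_a .
\]
Every limit point of the bounded family $v'$ therefore vanishes outside the support of $p$, solves \eqref{eq:constr}, and does at least as well as $v$. So it equals $v$.
\end{proof}

\subsection{Patchworks as zero sets}
Let $x$ lie in the relative interior of a cell $\sigma$, and choose $z$ with $\mu_\sigma(z)=x$. Set
\[
\psi_a(x)=\frac{|c_az^a|}{\sum_{b\in A\cap\sigma}|c_bz^b|}\quad\text{for }a\in A\cap\sigma,\qquad \psi_a(x)=0\quad\text{otherwise}.
\]
By the basic properties of moment maps \cite[Section 4.2]{Ful93}, $\psi=(\psi_a)$ is well defined and continuous on $\Delta$, and smooth on each open cell. The vector $\psi(x)$ is the unique minimizer of
\begin{equation}\label{eq:entropy}
\sum p_a\log(p_a/|c_a|)
\end{equation}
among probability vectors on $A\cap\sigma$ with barycentre $x$.

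On an open $n$-cell, $\log(\psi_a(x)/|c_a|)$ is an affine function of $a\in A\cap\sigma$. Differentiating $\sum\psi_a=1$ and $\sum\psi_aa=x$ thus gives
\begin{equation}\label{eq:dpsi}
d\psi(x)=D_{\psi(x)} .
\end{equation}
In particular $\psi$ is $C$-Lipschitz on $\Delta$.

Give $L$ an invariant Hermitian metric, and let $e_a$ be the section $z^a$ divided by its norm. It is smooth away from the divisors of the facets that do not contain $a$, and $\psi_a$ vanishes on those facets. One has $e_a/e_b=e^{i\langle a-b,\theta\rangle}$. With $u_a=c_a/|c_a|$, the patchwork $M_{\Gamma,f}$ is the zero set of the continuous section
\[
s=\sum_{a\in A}\psi_a(x)\,u_a\,e_a .
\]
The condition defining a patchworking datum reads
\begin{equation}\label{eq:nondeg}
\sum_a\psi_a(x)\,u_ae^{i\langle a,\theta\rangle}\,(1,a)\ne0\qquad\text{for all }(x,\theta)\in\Delta\times\T .
\end{equation}

\begin{lemma}\label{lem:deform}
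There are patchworking data $(\Gamma^t,f^t)$, $t\in[0,1]$, with exponents in $A$, such that $(\psi^t(x),u^t)$ is continuous in $(t,x)$ and $(\Gamma^1,f^1)=(\Gamma,f)$, while $\Gamma^0$ is a triangulation and $f^0$ is the sum of the monomials at its vertices.
\end{lemma}

\begin{proof}
A generic function $\lambda\colon A\to\R$ induces a convex triangulation of each cell of $\Gamma$. These agree on common faces, and form a triangulation $\Gamma^0$, which need not be convex. Let $\psi^0$ be its barycentric coordinates, extended by zero to $A$, and let $u^0_a=1$.

Take the coefficients $t^{\lambda(a)}$ on the subdivision $\Gamma$. As $t\to0$, the minimizer of \eqref{eq:entropy} tends to the unique minimizer of $\sum p_a\lambda(a)$, which is $\psi^0(x)$. The convergence is uniform in $x$, since all these maps are $C$-Lipschitz. For the same reason $\psi$ depends continuously on $(c_a)\in(\C^*)^A$.

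Condition \eqref{eq:nondeg} holds for $t=0$ by affine independence, hence for small $t$. The set of coefficients violating it is closed and constructible, and its complement is non-empty. So it lies in a proper subvariety of $(\C^*)^A$, and its complement is path connected. We can therefore continue the path $(t^{\lambda(a)})$ until it reaches $(c_a)$.
\end{proof}

\subsection{Membranes and handles}\label{sec:memb}
In this subsection and in Section \ref{sec:taut}, we write $q=n-1$ and assume $q\ge3$.

Let $M$ be a connected cooriented $k$-dimensional submanifold of codimension $2$, with exterior $E$. A \emph{$j$-membrane} is an embedded $j$-disc $D$ that meets $M$ exactly along $\partial D$ and leaves $M$ in a normal direction. It defines a map $(D,\partial D)\to(E,\partial E)$.

A \emph{thickening} of $D$ is an embedded $D\times D^{k+1-j}$ meeting $M$ in $\partial D\times D^{k+1-j}$. It amounts to a unit normal field on $D$ that is orthogonal to $M$ along $\partial D$. \emph{Surgery} along $D$ replaces $\partial D\times D^{k+1-j}$ by $D\times S^{k-j}$. It is undone by surgery along the cocore $\{0\}\times D^{k+1-j}$.

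Now let $k=2q$. A \emph{stabilization} $M^+$ of $M$ is the result of surgery along a $q$-membrane that is null-homotopic in $(E,\partial E)$.

\begin{lemma}\label{lem:stab}
The hypersurface $M^+$ is unique up to isotopy, and $\chi(M^+)=\chi(M)+2(-1)^q$. Stabilization changes neither $\pi_1(M)$ nor $\pi_1(E)$.
\end{lemma}

\begin{proof}
Two such membranes are homotopic. We have $2q+1<\dim E$ and $2(q-1)+1<\dim M$, so a generic homotopy is an isotopy of membranes. The normal sphere of a $q$-membrane is $S^{q+1}$, so a thickening exists and is unique up to homotopy. The formula for $\chi$ is clear. The last claim follows from general position, since the membrane, the cocore and their boundaries have codimension at least $3$ in the relevant spaces.
\end{proof}

A \emph{handle} $H$ of $M$ consists of two $(q+1)$-membranes $D,D^*$ and a thickening of $D$. We require that $\partial D$ and $\partial D^*$ cross transversally in $M$ at a single point, that $D$ and $D^*$ leave $M$ in different directions there, and that they are otherwise disjoint. We write $M_H$ for the result of surgery along $D$, using a thin thickening.

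\begin{lemma}\label{lem:handle}
For every handle $H$ of $M$, the hypersurface $M$ is a stabilization of $M_H$. Conversely, $M^+$ has a handle $H$ with $(M^+)_H$ isotopic to $M$.
\end{lemma}

\begin{proof}
Let $y$ be the crossing point. We may assume that $\partial D^*$ meets the thickening in $\{y\}\times D^q$. This disc is parallel to the cocore, and $D^*$ is a null-homotopy of it in the exterior of $M_H$, relative to the boundary of that exterior. For the converse, stabilize along a small hemisphere in a chart. The cocore and the half-ball bounded by the hemisphere form a handle.
\end{proof}

\begin{defi}
A \emph{trivial system of genus $g$} in $M$ consists of:
\begin{itemize}
\item a closed $2n$-ball $B\subset Y$ whose interior misses $M$;
\item a compact $(q-1)$-connected $2q$-manifold $\Phi\subset M\cap\partial B$;
\item classes $\alpha_1,\beta_1,\dots,\alpha_g,\beta_g\in H_q(\Phi;\Z)$ on which the Seifert form $\ell$ of $\Phi\subset\partial B$ satisfies
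\end{itemize}
\begin{equation}\label{eq:system}
\ell(\alpha_i,\beta_j)=\delta_{ij},\qquad \ell(\beta_i,\alpha_j)=\ell(\alpha_i,\alpha_j)=\ell(\beta_i,\beta_j)=0 .
\end{equation}
\end{defi}

The intersection form of $\Phi$ is $\pm(\ell+(-1)^q\,\ell^{\mathrm T})$. By the Hurewicz theorem and the Whitney trick, the classes are thus represented by embedded spheres $S_i,S_i^*\subset\Phi$ whose only intersections are one transverse point of $S_i\cap S_i^*$ for each $i$.

\section{The symplectic model}

In this section we prove Theorem \ref{thm:model}. We use the family of Lemma \ref{lem:deform} throughout.

\subsection{Smoothing}
Fix a smooth probability density $\rho$ with compact support in the interior of $\Delta$. Fix a smooth function $\kappa\colon\R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For small $\delta>0$, put
\[
\bar\psi_a^{t,\delta}(x)=\int\psi^t_a\big((1-\delta)x+\delta y\big)\rho(y)\,dy,\qquad
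\psi_a^{t,\delta}=\bar\psi_a^{t,\delta}\cdot\kappa\big(\bar\psi_a^{t,\delta}/\sqrt\delta\big).
\]
These functions are smooth in $x$, their differentials are uniformly bounded, and they tend uniformly to $\psi_a^t$ as $\delta\to0$. Since $\bar\psi_a^{t,\delta}-\psi^t_a=O(\delta)$, the function $\psi_a^{t,\delta}$ vanishes near every facet not containing $a$. Hence
\[
s^{t,\delta}=\sum_a\psi_a^{t,\delta}u^t_ae_a
\]
is a smooth section of $L$. Let $M^{t,\delta}$ be its zero set. We write $s^{t,0}$ and $M^{t,0}=M_{\Gamma^t,f^t}$ for the unsmoothed objects.

Suppose that $s^{t_0,0}$ vanishes at $(x_0,\theta_0)$. Put $p=\psi^{t_0}(x_0)$ and choose $b$ with $p_b>0$. Near this point, $G=s^{t,\delta}/e_b$ is a function on $Y$. Put
\[
\gamma_a=u_a^{t_0}e^{i\langle a-b,\theta_0\rangle},\qquad w=\sum p_a\gamma_a(a-b)\in T_p\otimes\C .
\]
We have $\sum p_a\gamma_a=0$, and so $w\ne0$ by \eqref{eq:nondeg}.

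\begin{lemma}\label{lem:limit}
Let $(t,\delta,x,\theta)\to(t_0,0,x_0,\theta_0)$ with $\delta>0$. Then the Poisson bracket $\{\Re G,\Im G\}$ has a positive limit. Moreover, the restriction of $dG$ to $T_p\times\R^n$ converges to the surjective map
\[
\mathcal D\colon T_p\times\R^n\to\C,\qquad \mathcal D(\xi,\eta)=\sum\gamma_a(D_p\xi)_a+i\langle w,\eta\rangle .
\]
\end{lemma}

\begin{proof}
Let $\xi\in T_p$. By \eqref{eq:dpsi}, $d\bar\psi^{t,\delta}(x)\xi$ is $1-\delta$ times an average of vectors $D_{p'}\xi$, with $p'$ uniformly close to $p$. By Lemma \ref{lem:ls} it tends to $D_p\xi$. The same holds for $d\psi^{t,\delta}(x)\xi$. Indeed, the cut-off is eventually inactive if $p_a>0$, and it multiplies a quantity tending to $0$ by a bounded factor if $p_a=0$. This gives the limit $\mathcal D$.

Write $\partial G/\partial\theta_j=iw'_j$, so that $w'\to w$. On the open orbit,
\[
\{\Re G,\Im G\}=\sum_j\Im\Big(\overline{\frac{\partial G}{\partial x_j}}\,\frac{\partial G}{\partial\theta_j}\Big)
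=\Re\sum_a\overline{u_a^te^{i\langle a-b,\theta\rangle}}\;d\psi_a^{t,\delta}(w'),
\]
with differentials extended $\C$-linearly. The outer equality holds on the other orbits by continuity. Since the differentials are bounded, the limit is $\Re\sum\bar\gamma_a(D_pw)_a$.

Now $D_pw=(p_ah(a))$ for a complex affine function $h$. By \eqref{eq:constr}, we have $\sum p_a(\gamma_a-h(a))(1,a)=0$. Pairing this identity with the affine function $\bar h$ gives
\[
\sum\bar\gamma_a(D_pw)_a=\sum p_a|h(a)|^2,
\]
which is positive because $w\ne0$. This number is also the Poisson bracket of $\Re\mathcal D$ and $\Im\mathcal D$ on the symplectic space $T_p\times(\R^n/T_p^\perp)$. So these two linear forms are independent.
\end{proof}

By compactness, there is $\delta_0>0$ such that the bracket is positive at all zeros of $s^{t,\delta}$, for all $t$ and all $0<\delta\le\delta_0$. Hence $s^{t,\delta}$ vanishes transversally and $M^{t,\delta}$ is symplectic. Its symplectic normal bundle is isomorphic to $L$ as an oriented plane bundle. The sections $s^{t,\delta_0}$ depend continuously on $t$ in the $C^1$ topology, so the $M^{t,\delta_0}$ are all isotopic. We define
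\[
M=M^{1,\delta_0}.
\]
If $f$ is real, then so is $s^{1,\delta}$, and $M$ is invariant under conjugation.

\begin{prop}\label{prop:iso}
For every $t$, the sets $M^{t,0}$ and $M^{t,\delta_0}$ are isotopic. If $f$ is real, then $X_{\Gamma,f}$ and $M\cap\R Y$ are isotopic in $\R Y$.
\end{prop}

\begin{proof}
Fix $t$. We claim that the pair
\[
\big(Y\times[0,\delta_0],\ \{(y,\delta):y\in M^{t,\delta}\}\big)
\]
has $\delta$-preserving charts modelled on $(\R^{2n},\R^{2n-2})\times[0,\delta_0]$. This is clear where $\delta>0$.

Take a point $(x_0,\theta_0)$ of $M^{t,0}$. After an affine automorphism of $\Z^n$, the polytope equals $\R^k\times\R_{\ge0}^{n-k}$ near $x_0$. Then $x_j,\theta_j$ for $j\le k$ and $\sqrt{x_j}\,e^{i\theta_j}$ for $j>k$ are local coordinates on $Y$. We have $T_p\subset\R^k$, so $\mathcal D$ is an isomorphism on some real plane $\Pi\subset T_p\times\R^k$.

By Lemma \ref{lem:limit}, there is $\varepsilon>0$ such that
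\[
|G(y)-G(y')|\ge\varepsilon|y-y'|\qquad\text{whenever } y-y'\in\Pi,
\]
for all small $\delta>0$ and all $y,y'$ in a fixed small neighbourhood. The inequality passes to the limit $\delta=0$. So the continuous map $(y,\delta)\mapsto(G(y),\,y\bmod\Pi,\,\delta)$ is injective. It is the required chart, by invariance of domain applied after extending $G$ evenly in $\delta$.

The total zero set is thus a proper topological submersion over $[0,\delta_0]$, hence a product \cite[Essay II, \S1]{KS77}. We obtain a locally flat isotopy of embeddings, and it extends to $Y$ by \cite[Corollary 1.4]{EK71}.

In the real case, use the coordinates $x_j$ for $j\le k$ and $\pm\sqrt{x_j}$ for $j>k$ on $\R Y$. The vector $w$ is real and $\mathcal D(w,0)>0$, so the same argument applies with $\Pi=\R w$.
\end{proof}

\subsection{Heredity}

\begin{prop}\label{prop:her}
The hypersurface $M$ is taut.
\end{prop}

\begin{proof}
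By Proposition \ref{prop:iso}, a homeomorphism of $Y$ carries $M$ to the zero set $M^{0,0}$ of $s=s^{0,0}$. Let $U_\varepsilon=\{0<|s|<\varepsilon\}$. These sets are cofinal with the images of the punctured tubular neighbourhoods of $M$. So it is enough to show that $(Y\setminus M^{0,0},U_\varepsilon)$ is $(n-1)$-connected for all $0<\varepsilon<1$.

Here the $\psi_a$ are the barycentric coordinates of $\Gamma^0$. Put $\gamma_a=e^{i\langle a,\theta\rangle}$ and $G=\sum\psi_a\gamma_a$, so that $|s|=|G|\le1$. For a simplex $\sigma$, let $F_\sigma$ be the smallest face of $\Delta$ containing it. Let $\sigma^\perp\subset\T$ be the subgroup on which the $\gamma_a$ agree for all vertices $a$ of $\sigma$. Then
\[
\Sigma:=\{|s|=1\}=\bigsqcup_{\sigma\in\Gamma^0}\operatorname{relint}(\sigma)\times\big(\sigma^\perp/F_\sigma^\perp\big).
\]
The piece indexed by $\sigma$ is a smooth submanifold of dimension $\dim F_\sigma\le n$.

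On $\sigma\times\T$, consider the flow
\[
\dot\psi_a=-\psi_a\big(\Re(\bar G\gamma_a)-|G|^2\big),\qquad
\dot\theta=\sum_a\psi_a\Im(\bar G\gamma_a)\,a .
\]
It preserves $\sum\psi_a=1$ and every face of $\sigma$, and these flows agree on common faces. Over a face $F$ of $\Delta$ they commute with translation by $F^\perp$. So they define a continuous flow on $Y$. This flow fixes $M^{0,0}$ pointwise, and
\[
\frac{d}{d\tau}|G|^2=-2\sum_a\psi_a\big(\Re(\bar G\gamma_a)-|G|^2\big)^2-2|\dot\theta|^2 .
\]

Suppose that the right-hand side vanishes. We always have $\sum\psi_a\Im(\bar G\gamma_a)=0$, and the vertices of $\sigma$ are affinely independent. Hence $\bar G\gamma_a=|G|^2$ whenever $\psi_a>0$, which means that $|G|$ is $0$ or $1$. The flow therefore preserves $U_\varepsilon$, and carries every compact subset of $Y\setminus(M^{0,0}\cup\Sigma)$ into $U_\varepsilon$ in finite time.

Finally, a map $(D^j,S^{j-1})\to(Y\setminus M^{0,0},U_\varepsilon)$ with $j\le n-1$ can be moved off $\Sigma$ by general position. The flow then compresses it into $U_\varepsilon$.
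\end{proof}

\subsection{Euler characteristics}

\begin{prop}\label{prop:euler}
The manifolds $M$ and $V$ have the same Euler characteristic, signature and integral homology.
\end{prop}

\begin{proof}
Both are symplectic and dual to $c_1(L)$, and for both the total Chern class is the restriction of $c(Y)/(1+c_1(L))$. So they have the same Chern numbers, hence the same Euler characteristic and signature. By heredity, their homology in degrees below $n-1$ is that of $Y$, which is torsion-free. Poincar\'e duality determines the groups above degree $n-1$, and shows that the middle group is free. Its rank is given by the Euler characteristic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:real}]
Conjugation is an anti-symplectic involution of $M$, with fixed set homeomorphic to $X_{\Gamma,f}$. The inequality follows from the Smith inequality and Proposition \ref{prop:euler}.

The involution is anti-linear for some compatible almost complex structure on $M$. Rokhlin's proof of the congruence uses only Smith theory, the $G$-signature theorem, and the expression of the Wu class by Chern classes, see \cite{DK00}. It therefore applies to $M$.
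\end{proof}

\section{Taut hypersurfaces}\label{sec:taut}

In the first two subsections, $Y$ and $c$ are as in Theorem \ref{thm:taut}. Let $L$ be a line bundle with $c_1(L)=c$, and let $P\to Y$ be its unit circle bundle. Then $\pi=\pi_1(P)$ is cyclic of order $d$. We put $\Lambda=\Z[\pi]$.

A hypersurface $M$ dual to $c$ is the transverse zero set of a section of $L$. Normalizing this section embeds the exterior $E$ in $P$, and identifies $\partial E$ with $P|_M$ up to homotopy. If $M$ is taut, it is simply connected and
\[
\pi_1(E)\cong\pi_1(\partial E)\cong\pi_1(P|_M)\cong\pi .
\]

\subsection{Poincar\'e duality and stable isotopy}

\begin{proof}[Proof of Theorem \ref{thm:taut}(1)]
A generic homotopy of sections gives a cobordism $W\subset Y\times[0,1]$ from $M_0$ to $M_1$, of dimension $2q+1$. Let $N$ be a tubular neighbourhood of $W$ and $X$ its exterior. Put
\[
\partial_NX=N\cap X,\qquad \partial_iX=\partial_NX\cup E_i\quad(i=0,1),
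\]
where $E_i$ is the exterior of $M_i$.

We use the theorem of Kato and Matsumoto \cite{KM72}, see also \cite{Fre77}. It says that a $k$-dimensional submanifold of codimension $2$, with $k\ge5$, can be changed by ambient surgeries in its interior so that its exterior is $\lfloor k/2\rfloor$-connected relative to the normal circle bundle. We may thus assume that $(X,\partial_NX)$ is $q$-connected. As above, $W$ is then simply connected and $\pi_1(X)\cong\pi$. Since the $M_i$ are taut, the pairs $(\partial_iX,\partial_NX)$ and $(X,\partial_iX)$ are $q$-connected.

\medskip\noindent{\bf Step 1: duality.}
For every $\Lambda$-module $\mathcal B$, we claim that
\begin{equation}\label{eq:dual}
H^{2q+3-j}(X,\partial_1X;\mathcal B)\cong H_j(X,E_0;\mathcal B)\cong H_j(X,\partial_0X;\mathcal B).
\end{equation}
The first isomorphism is Poincar\'e--Lefschetz duality. For the second, put $\widehat P=P\times[0,1]$ and $P_0=P\times\{0\}$. A section of $L$ defining $W$ identifies $\widehat P|_X$ with $X\times S^1$, and we regard $X$ as $X\times\{1\}$. The inclusion $\partial_NX\subset\widehat P|_N$ is a homotopy equivalence, and so is its restriction over $Y\times\{0\}$. With coefficients in $\mathcal B$, we obtain
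\begin{align*}
H_j(X,E_0)&\cong H_{j+1}(\widehat P,\,X\cup P_0)\cong H_{j+1}(\widehat P,\,X\cup\widehat P|_N\cup P_0)\\
&\cong H_{j+1}\big((X,\partial_0X)\times(S^1,1)\big)\cong H_j(X,\partial_0X).
\end{align*}

\medskip\noindent{\bf Step 2: moving a membrane through the boundary.}
By the Hurewicz theorem and the connectivity of $(\partial_0X,\partial_NX)$, every class in $H_{q+1}(X,\partial_0X;\Lambda)$ comes from $\pi_{q+1}(X,\partial_NX)$. By general position it is represented by a $(q+1)$-membrane of $W$, and finitely many classes are represented by disjoint membranes.

Drag such a membrane along an arc in $W$ until it crosses $Y\times\{0\}$. We get a disc $K$ in the same class, up to an element of $\pi$. Its boundary consists of a $q$-disc in $W$ and a small hemispherical $q$-membrane $K_0$ of $M_0$. A regular neighbourhood of $(Y\times\{0\})\cup K$ is a collar, and it meets $W$ in the trace of the surgery along $K_0$. Removing this collar leaves a cobordism $W'$, in a copy of $Y\times[0,1]$, from $M_0^+$ to $M_1$. Its exterior $X'$ satisfies
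\begin{equation}\label{eq:move}
H_*(X',\partial_0X';\Lambda)\cong H_*(X,\partial_0X\cup K;\Lambda)
\end{equation}
by excision, and this identification respects Whitehead torsion.

One recovers $X$ from $X'$ by attaching a $(q+2)$-handle, and $W$ from $W'$ by attaching a $(q+1)$-handle. So $X'\to X$ is $(q+1)$-connected and $\partial_NX'\to\partial_NX$ is $q$-connected. Hence $(X',\partial_NX')$ is still $q$-connected, and no fundamental group changes. The same move can be made at the top. We keep the notation $W,X,E_i$ after such moves.

\medskip\noindent{\bf Step 3: killing the homology.}
Apply the move at the bottom to a finite set of generators of $H_{q+1}(X,\partial_0X;\Lambda)$. By \eqref{eq:move}, the pair $(X,\partial_0X)$ now has no homology in degrees $\le q+1$. By \eqref{eq:dual}, we get $H^j(X,\partial_1X;\mathcal B)=0$ for all $j\ge q+2$ and all $\mathcal B$. The pair $(X,\partial_1X)$ is also $q$-connected. Its homology is therefore concentrated in degree $q+1$, and
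\[
Q=H_{q+1}(X,\partial_1X;\Lambda)
\]
is finitely generated and stably free \cite[Lemma 2.3]{Wal70}.

By \eqref{eq:dual}, the dual of $Q$ is $H_{q+2}(X,\partial_0X;\Lambda)$. By \eqref{eq:move}, a further move at the bottom along a trivial membrane adds a summand $\Lambda$ to this module. So we may assume that $Q$ is free of rank $r\ge2$. The map $GL_r(\Lambda)\to K_1(\Lambda)$ is then onto \cite{Bas64}. Hence $Q$ has a basis for which the torsion of $(X,\partial_1X)$ vanishes. Apply the move at the top to this basis. The pair $(X,\partial_1X)$ becomes acyclic over $\Lambda$, with zero torsion.

\medskip\noindent{\bf Step 4: conclusion.}
The ends of $W$ are now iterated stabilizations $M_0'$ and $M_1'$ of $M_0$ and $M_1$. By \eqref{eq:dual}, the pair $(X,E_0)$ is acyclic. Excision in $Y\times[0,1]$ and the Thom isomorphism give
\[
H_{j-1}(W,M_0';\Z)\cong H_j(X,E_0;\Z)=0 .
\]
So $W$ is a simply connected $h$-cobordism, hence a product. Then $N$ and $\partial_NX$ are products too. It follows that $X$ is an $h$-cobordism relative to $\partial_NX$, with the same torsion as $(X,\partial_1X)$. By the $s$-cobordism theorem, the product structure extends to $X$.

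We have obtained a pseudo-isotopy of $Y$ carrying $M_1'$ to $M_0'$. As $Y$ is simply connected of dimension at least $5$, these hypersurfaces are isotopic by Cerf's theorem \cite{Cer70}. Since $\chi(M_0)=\chi(M_1)$, the numbers of stabilizations agree.
\end{proof}

\subsection{Cancellation}

\begin{lemma}\label{lem:syshandle}
A trivial system $(B,\Phi,\alpha,\beta)$ of genus $1$ yields a handle $(D,D^*)$ contained in $\operatorname{int}B\cup\Phi$, with $[\partial D]=\alpha$ and $[\partial D^*]=\beta$.
\end{lemma}

\begin{proof}
Represent $\alpha$ and $\beta$ by spheres $S,S^*$ in the interior of $\Phi$ that cross once. A $q$-sphere in $\partial B=S^{2q+1}$ is unknotted. So $S$ bounds an embedded disc $D\subset B$ orthogonal to $\partial B$. The obstruction to extending the normal field of $\Phi\subset\partial B$ to a unit normal field on $D$ is $\pm\ell(\alpha,\alpha)=0$. Hence $D$ has a thickening.

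One of the two push-offs of $S^*$ from $\Phi$ in $\partial B$ has linking number $\pm\ell(\beta,\alpha)=0$ with $S$. By the Whitney trick, it bounds a disc in $B$ disjoint from $D$. Add the thin cylinder joining it to $S^*$, and tilt this cylinder slightly into $B$. The result is $D^*$.
\end{proof}

\begin{lemma}\label{lem:linear}
Given a trivial system of genus $g$ and $k$ homomorphisms $H_q(\Phi;\Z)\to\Z$, there is a trivial system of genus $g-2k$, with the same $B$ and $\Phi$, whose classes lie in all the kernels.
\end{lemma}

\begin{proof}
Intersect the common kernel with the span of the $\alpha_i$, and with the span of the $\beta_i$. This gives two primitive subgroups of corank at most $k$. Modulo any prime, the pairing $\ell$ between them has rank at least $g-2k$. So its Smith normal form has at least $g-2k$ entries equal to $1$. The vanishing conditions in \eqref{eq:system} are inherited.
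\end{proof}

\begin{prop}\label{prop:cancel}
Let $M$ be a simply connected hypersurface whose exterior has fundamental group of order $d$. Assume that $M$ has a trivial system of genus $8d+9$. Then $M_H$ and $M_{H'}$ are isotopic for any two handles $H,H'$ of $M$.
\end{prop}

\begin{proof}
If $H$ and $H'$ are disjoint, then $M_H$ and $M_{H'}$ are both stabilizations of $(M_H)_{H'}$ by Lemma \ref{lem:handle}. They are then isotopic by Lemma \ref{lem:stab}. So it suffices to find a handle disjoint from the four discs $D_1,\dots,D_4$ of $H$ and $H'$.

We first avoid their boundaries. Apply Lemma \ref{lem:linear} to the intersection numbers in $M$ with the four spheres $\partial D_i$. We get a trivial system of genus $8d+1$ on which these numbers vanish. Represent it by spheres $S_j,S_j^*$, and join the pairs $S_j\cup S_j^*$ in a chain by arcs. This forms a $(q-1)$-connected complex $Z\subset\Phi$.

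Since $M$ is simply connected and $q\ge3$, the Whitney trick gives an isotopy of $M$ moving $Z$ off the $\partial D_i$. Generic Whitney discs miss all the spheres involved, so no new intersections appear. Extend this isotopy to $(Y,M)$, apply it to the system, and replace $\Phi$ by a thin regular neighbourhood of $Z$. Now $\Phi$ is disjoint from the $D_i$.

Next we avoid their interiors. Choose lifts of $\operatorname{int}B$ and of each $\operatorname{int}D_i$ to the universal cover of $Y\setminus M$. Comparing these lifts splits each $D_i\cap\operatorname{int}B$ into $d$ open and closed parts, indexed by the fundamental group. Intersection with these parts defines $4d$ homomorphisms
\[
H_q(\Phi;\Z)\cong H_{q+1}(\operatorname{int}B\cup\Phi,\Phi;\Z)\longrightarrow\Z .
\]
Lemma \ref{lem:linear} provides a trivial system of genus $1$ in their kernels, and Lemma \ref{lem:syshandle} turns it into a handle $(D,D^*)$.

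The intersection numbers of $D$ and $D^*$ with each $D_i$ vanish in the group ring. So the Whitney trick in $Y\setminus M$ gives a compactly supported isotopy moving $D\cup D^*$ off the $D_i$. Here again, generic Whitney discs miss all six discs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:taut}(2)]
Let $r$ be minimal such that the $r$-fold stabilizations of $M_0$ and $M_1$ are isotopic, and suppose $r\ge1$. Stabilize $M_0$ away from its trivial system. By Lemma \ref{lem:stab}, the resulting hypersurface satisfies the hypotheses of Proposition \ref{prop:cancel}. By Lemma \ref{lem:handle}, it has two handles whose surgeries give the $(r-1)$-fold stabilizations of $M_0$ and of $M_1$. These are then isotopic, a contradiction.
\end{proof}

\subsection{Trivial systems in algebraic hypersurfaces}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorems \ref{thm:model} and \ref{thm:taut}, it is enough to find a trivial system of genus $g(n,m)$ in $V$. We may assume that $m\Delta_n\subset\Delta$. Then $\sum_j(z_j-1)^m$ is a section of $L$ with an isolated singularity at $(1,\dots,1)$.

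Subtract a small constant, and perturb generically to obtain $V$. In a Milnor ball, $V$ is isotopic to a page of the Milnor fibration pushed into the ball \cite[\S5]{Mil68}. So there is a smaller ball $B$, whose interior misses $V$, with a copy $\Phi\subset V\cap\partial B$ of the page. This page is $(q-1)$-connected.

The Seifert form of a sum of singularities in separate variables is, up to sign, the tensor product of their Seifert forms \cite{Sak74}. So, up to sign and transposition, the form of $\Phi$ is that of Lemma \ref{lem:comb} below. Neither operation affects the existence of classes satisfying \eqref{eq:system}, and that lemma concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:proj}]
Take $m=d$. If $j=\lfloor d/3\rfloor\ge4$, then $g(n,d)\ge j^4\ge24j+25\ge8d+9$. Now let $n\ge11$. For $4\le d\le11$ we have $g(n,d)\ge2^7\ge97$, and for $d=3$ we have $g(n,3)\ge\binom73\ge33$.
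\end{proof}

\appendix
\section{A lemma on the Fermat lattice}

Consider the free abelian group with basis $\epsilon_u$, for $u\in\{1,\dots,m-1\}^n$. Define a bilinear form by
\[
\ell(\epsilon_u,\epsilon_v)=
\begin{cases}
(-1)^{\sum_j(v_j-u_j)}&\text{if }v-u\in\{0,1\}^n,\\
0&\text{otherwise.}
\end{cases}
\]

\begin{lemma}\label{lem:comb}
For $n\ge4$ and $m\ge3$, there are $g(n,m)$ pairs $(\alpha_i,\beta_i)$ satisfying \eqref{eq:system}.
\end{lemma}

\begin{proof}
Consider a box $u+\{0,1\}^4\times\{0\}^{n-4}$ of indices, and label its basis vectors by words of length four. Put
\[
\alpha=\epsilon_{1000}+\epsilon_{0100}+\epsilon_{0010}+\epsilon_{1100}+\epsilon_{1010}+\epsilon_{0110},\qquad \epsilon=\epsilon_{1001}.
\]
Then $\ell(\alpha,\alpha)=6-6=0$. We also have $\ell(\alpha,\epsilon)=-1$, $\ell(\epsilon,\alpha)=0$ and $\ell(\epsilon,\epsilon)=1$. So $\alpha$ and $\beta=-\alpha-\epsilon$ satisfy \eqref{eq:system} with $g=1$.

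Let the first four coordinates of $u$ range over $1,4,\dots,3\lfloor m/3\rfloor-2$. Let the remaining ones range over a set $J\subset\{1,\dots,m-1\}^{n-4}$ in which no difference of distinct elements lies in $\{0,1\}^{n-4}$. Distinct boxes are then orthogonal on both sides. One may take for $J$ the points with odd coordinates, or the points of $\{1,2\}^{n-4}$ having exactly $\lfloor(n-4)/2\rfloor$ coordinates equal to $2$. The larger of these two choices gives $g(n,m)$ boxes.
\end{proof}

\end{document}
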